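\documentclass[11pt]{article}
\usepackage[top=27mm,bottom=27mm,left=22mm,right=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\PG}{\operatorname{PG}}

\title{The Optimal Uniform Constant in Segre's Problem\\ on Arcs in Planes of Prime Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An arc of $\PG(2,q)$ is a set of points no three of which are collinear.
For odd $q$, Segre proved that the arcs of size $q+1$ are the conics, and
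he asked how large an arc must be before it is forced to lie on a conic.
For a prime $p$, the best answer has been Voloch's bound
$\frac{44}{45}p+O(1)$ from 1990. In this paper, we prove that for every odd
prime $p$, every arc of $\PG(2,p)$ with more than $\frac67(p+1)$ points lies
on a conic. A $12$-arc of $\PG(2,13)$ shows that $\frac67$ is the smallest
constant valid for all odd primes. The proof marks a point of the arc and
expands the tangent envelope transversally to the dual line of that point,
following an idea that Fang introduced for deep holes of Reed--Solomon codes.
The first two transverse coefficients show that the arc lies on the graph
of a rational function with simple poles. The third shows that this function
has only one pole.
\end{abstract}

\section{Introduction}

Let $q$ be an odd prime power, and let $\PG(2,q)$ be the projective plane
over $\F_q$. An \emph{arc} is a set of points no three of which are
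collinear, and it is \emph{complete} if no larger arc contains it. An arc of
size $n\ge3$ is the set of columns of a generator matrix of an $[n,3]$
maximum-distance-separable (MDS) code. Throughout, conics are nonsingular.

An arc has at most $q+1$ points, and Segre~\cite{SegreOvals} proved that the
arcs of this size are exactly the conics. For $q\ge7$, write $m'(2,q)$ for
the largest size of an arc that is not contained in a conic. This is the
size of the second largest complete arc. Its determination is the planar
case of the third of three problems posed by Segre in
1955~\cite{SegreNRC}; see also~\cite[Section~1]{BLsurvey}.

\begin{problem}[Segre]\label{prob:segre}
For which $n$ is every arc of size $n$ in $\PG(2,q)$ contained in a conic?
\end{problem}

The answer depends on the arithmetic of $q$. If $q>9$ is a square, there are
complete arcs of size $q-\sqrt q+1$~\cite{Kestenband,FHT}. Over prime fields,
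a fixed proportion of the points already forces a conic~\cite{VolochPrime}.
This leads to a uniform form of Problem~\ref{prob:segre}: find the least
constant $c$ such that, for every odd prime $p$, every arc of $\PG(2,p)$ with
more than $c(p+1)$ points lies on a conic. We determine this constant.

\subsection{Related Work}

Most upper bounds start from the envelope of Segre~\cite{SegreIntro}, an
algebraic curve in the dual plane that contains all tangents of the arc.
Applying the Hasse--Weil bound to it, Segre, and later Thas~\cite{Thas},
obtained $m'(2,q)\le q-\frac14\sqrt q+O(1)$. Voloch used instead the
St\"ohr--Voloch theorem~\cite{SV} for the linear system of conics. For primes
$p$, his result~\cite{VolochPrime}, in the form recorded in~\cite{HS}, is
\begin{equation}\label{eq:voloch}
 m'(2,p)\le\frac{44}{45}\,p+\frac89 .
\end{equation}
Related arguments were given for nonsquare $q$ by Voloch~\cite{VolochNonsquare}
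and for characteristic at least five by Hirschfeld and Korchm\'aros~\cite{HK}.
Ball and Lavrauw~\cite{BLplanar} replaced the envelope by low-degree curves
through the arc itself. They improved the bound for square $q$, and showed
that arcs of $\PG(2,p)$ with at least $p-\sqrt p+\frac72$ points lie on a
conic, which is better than \eqref{eq:voloch} for a bounded range of primes.
To our knowledge, the constant $44/45$ has not been improved since 1990.

In the other direction, cosets on plane cubics give arcs with about $p/2$
points that are not on a conic~\cite{Zirilli,VolochCubic}. The exact value of
$m'(2,p)$ is known for $p\le31$, in the larger cases by computer
classification~\cite{HS,Coolsaet}.

The length of MDS codes has seen more progress. Ball~\cite{Ball} proved the
MDS conjecture over prime fields. Recently, Chen and Huang~\cite{ChenHuang}
proved it in characteristic two, and Fan~\cite{Fan} proved it in a linear
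range of dimensions in odd characteristic. These results bound the size of an
arc and do not address Problem~\ref{prob:segre}.

Our starting point is Fang's proof~\cite{Fang} of the Cheng--Murray
conjecture. A deep hole of a full-length Reed--Solomon code gives an arc with
a marked point, and the projection from that point is the affine part of a
normal rational curve. Fang computes the envelope along the dual hyperplane
of the marked point. From its first transverse coefficient he obtains linear
differential constraints on the last coordinate of the arc. Chen and
Huang~\cite{ChenHuang} use a similar first-order identity, and a Frobenius
derivation, in characteristic two.

\subsection{Main Result and Proof Outline}

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime. Every arc of $\PG(2,p)$ with more than
$\frac67(p+1)$ points is contained in a conic. For $p=13$, there is an arc
with exactly $\frac67(p+1)$ points that is not contained in a conic.
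\end{theorem}

Thus the least uniform constant is $6/7$. The bound is smaller than both
\eqref{eq:voloch} and the bound of Ball and Lavrauw for every $p$, and it
enlarges the admissible deficiency from about $p/45$ to about $p/7$.
We do not determine $m'(2,p)$ for large $p$. What follows asymptotically is
only that $\limsup m'(2,p)/p$ lies between $1/2$ and $6/7$.

Theorem~\ref{thm:main} has the following consequences. Generalized
Reed--Solomon codes are understood to allow evaluation at infinity.

\begin{corollary}\label{cor:mds}
Let $p$ be an odd prime, and let $C$ be a linear $[n,k]$ MDS code over $\F_p$
with $3\le k\le n-3$. If $\max\{k,n-k\}>\frac67(p+1)-3$, then $C$ is a
generalized Reed--Solomon code.
\end{corollary}

\begin{corollary}\label{cor:near}
For every prime $p\ge19$, every arc of $\PG(2,p)$ with at least $p-4$ points
is contained in a conic.
\end{corollary}

We now outline the proof. Let the arc have $p+2-t$ points. In the plane, the
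projection from any point of the arc is a subset of a line, so every point
can serve as a marked point in Fang's sense. The other points then form the
graph of a function $y\mapsto u_y$. The new difficulty is that its domain is
an unknown subset of $\F_p$ that omits $t$ values, and each omitted value
contributes free parameters to the first-order constraint. We therefore need
higher transverse coefficients, and these are nonlinear in $u$.

We obtain all of them from one polynomial identity, by applying the
derivation $\sum\xi_i^p\,\partial/\partial\xi_i$ to the envelope. The
first-order term says that a certain function interpolating $u$ has
derivative $(X^p-X)R$, where $R$ is a rational function of degree $O(t)$.
The second-order term gives a linear relation for the same function.
Eliminating it, in the spirit of Stepanov's method~\cite{Stepanov}, produces a
polynomial of degree at most $7t-p-8$. When this number is negative, $u$
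agrees with a rational function $U$ with simple poles, and $U''=R$.

The third-order term then gives information about the \emph{other} dual
lines. Exchanging the roles of two points of the arc, we find that
$3RR''-4R'^2$ vanishes at every point of the domain of $u$. This is the
differential equation of the conics through the marked point, and a degree
count shows that it holds identically.

\subsection{Organization}

Section~\ref{sec:envelope} constructs the envelope and its Frobenius
derivative. Section~\ref{sec:transverse} expands them at a marked point.
Section~\ref{sec:rigidity} proves that the arc lies on a rational graph and
computes the third transverse coefficient. Section~\ref{sec:completion}
proves Theorem~\ref{thm:main} and its corollaries.

\section{The Tangent Envelope and Its Frobenius Derivative}\label{sec:envelope}

In this section, we attach two ternary forms to an arc. Until
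Section~\ref{sec:completion}, $p\ge5$ is a prime and $\A$ is an arc of
$\PG(2,p)$ with
\[
 |\A|=p+2-t\ge4 .
\]
Fix a vector in $\F_p^3$ representing each $a\in\A$. Let
$\ell_a(\xi)=a\cdot\xi$, and let $L_a$ be the line $\ell_a=0$ of the dual
plane. No three of these lines are concurrent. Put
\[
 Q=\prod_{a\in\A}\ell_a,\qquad Q_a=Q/\ell_a .
\]

If $\xi$ lies on $L_a$, then so does
$\xi^{(p)}=(\xi_0^p,\xi_1^p,\xi_2^p)$. Hence the cross product satisfies
\[
 \xi\times\xi^{(p)}=\omega_a(\xi)\,a
\]
for a binary form $\omega_a$ of degree $p+1$ on $L_a$. If $\lambda,\mu$ are
coordinates on $L_a$ defined over $\F_p$, then $\omega_a$ is a nonzero
multiple of $\lambda^p\mu-\lambda\mu^p$. Its zeros are the $p+1$ rational
points of $L_a$, all simple. The restriction of $Q_a$ has $p+1-t$ simple
rational zeros, so
\[
 f_a=\frac{\omega_a}{Q_a|_{L_a}}
\]
is a binary form of degree $t$. Its zeros represent the $t$ tangents of $\A$
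at $a$.

The next lemma is due to Segre~\cite{SegreIntro}; see also~\cite{BLsurvey}.
We include a proof for the normalization used here.

\begin{lemma}[Tangent envelope]\label{lem:envelope}
There is a form $\Phi$ of degree $2t$ over $\F_p$ such that
$\Phi|_{L_a}=f_a^2$ for every $a\in\A$.
\end{lemma}

\begin{proof}
Let $a,b\in\A$ be distinct and put $\xi=a\times b$. Choose $v\in\F_p^3$ with
$a\cdot v=0$ and $b\cdot v=1$. Then $\xi\times v=-a$, so
$\omega_a(\xi+sv)=s-s^p$, while $\ell_b(\xi+sv)=s$. Therefore
\[
 f_a(\xi)=\prod_{c\ne a,b}\ell_c(\xi)^{-1}.
\]
Exchanging $a$ and $b$ replaces $\xi$ by $-\xi$. By homogeneity,
$f_b(\xi)=\pm f_a(\xi)$. Thus the forms $f_a^2$ agree at the intersections of
the lines.

Order the arc as $a_1,a_2,\ldots$, and suppose that $\Phi$ has the required
restriction to the first $j$ lines. On $L_{a_{j+1}}$, the form
$f_{a_{j+1}}^2-\Phi$ vanishes at $j$ distinct points. It therefore equals
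$\ell_{a_1}\cdots\ell_{a_j}G$ for a binary form $G$, possibly zero. Extend $G$
to a ternary form and add $\ell_{a_1}\cdots\ell_{a_j}G$ to $\Phi$. This
corrects the next line without changing the earlier ones.
\end{proof}

Fix such a form $\Phi$, and consider the derivation
\[
 \delta=\sum_{i=0}^2\xi_i^p\frac{\partial}{\partial\xi_i}.
\]
It is the derivation that sends each linear form $\lambda$ over $\F_p$ to
$\lambda^p$. In particular, it has the same expression in every coordinate
system over $\F_p$.

\begin{proposition}\label{prop:H}
There is a form $H$, either zero or of degree $3t-3$, such that
\begin{equation}\label{eq:H}
 \delta(\Phi Q^2)=2Q^3H .
\end{equation}
\end{proposition}

\begin{proof}
Since $\delta\ell_a=\ell_a^p$, the derivation $\delta$ induces a derivation
of the binary forms on $L_a$. It kills $\lambda^p\mu-\lambda\mu^p$, and hence
$\omega_a$. The form $\Phi Q_a^2$ restricts to $\omega_a^2$, so $\ell_a$
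divides $\delta(\Phi Q_a^2)$. It follows that
\[
 \delta(\Phi Q^2)=2\ell_a^{p+1}\Phi Q_a^2+\ell_a^2\,\delta(\Phi Q_a^2)
\]
is divisible by $\ell_a^3$ for every $a$, and hence by $Q^3$. The quotient
has degree $2(p+2)+(p-1)-3(p+2-t)=3t-3$.
\end{proof}

For $a\in\A$, define
\begin{equation}\label{eq:Ra}
 R_a=\frac{H|_{L_a}}{f_a^3}.
\end{equation}
This is a homogeneous rational function of degree $-3$ on $L_a$. Multiplying
$\Phi$, $Q$ or $f_a$ by a nonzero constant changes $R_a$ only by a nonzero
constant, and we shall make such rescalings freely.

\section{Transverse Expansion at a Marked Point}\label{sec:transverse}

In this section, we expand \eqref{eq:H} along one of the lines $L_a$.

The degree of a rational function in $X$ is the degree of its numerator minus
that of its denominator, and $\deg0=-\infty$. Thus
$\deg\psi'\le\deg\psi-1$. The words \emph{pole} and \emph{zero} refer to
finite points over $\overline{\F}_p$.

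\subsection{Adapted Coordinates}

Choose a marked point $a\in\A$ and a second point $b\in\A$. Take coordinates
$(W,X,Z)$ over $\F_p$ with $\ell_a=Z$ and $\ell_b=W$. Because no three lines
are concurrent, the remaining forms $\ell_c$ are, up to scalars,
\[
 X-yW-u_yZ\qquad(y\in Y),
\]
where $Y\subseteq\F_p$ has $p-t$ elements and $u_y\in\F_p$. Let
$M=\F_p\setminus Y$ be the set of missing values. We set $W=1$ and write
\[
 F=X^p-X,\qquad f=\prod_{\tau\in M}(X-\tau),\qquad
 P=\prod_{y\in Y}(X-y-u_yZ).
\]
Note that $F'=-1$. After rescaling, $Q=ZP$ and $\Phi(1,X,0)=f^2$.

Since $p$ is odd, $\Phi(1,X,Z)$ has a unique square root $g$ in
$\F_p(X)[[Z]]$ with constant term $f$. Define
\[
 \theta=gP=\sum_{i\ge0}\theta_iZ^i,\qquad
 \varphi=\frac1\theta=\sum_{i\ge0}\varphi_iZ^i,\qquad
 m=\frac{H}{g^3}=\sum_{i\ge0}m_iZ^i .
\]
Then $\theta_0=F$. We write
\[
 R=m_0=\frac{H(1,X,0)}{f^3}.
\]
This is $R_a$ in the coordinate $X$, up to a nonzero constant, and
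$\deg R\le-3$.

The square $\theta^2=\Phi P^2=\sum_i\Theta_iZ^i$ is a polynomial, and
\begin{equation}\label{eq:binomial}
 \theta^{\pm1}=F^{\pm1}\Bigl(1+\sum_{i\ge1}\frac{\Theta_i}{F^2}Z^i\Bigr)^{\pm1/2}.
\end{equation}

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item All poles of the functions $\theta_i$ and $m_i$ lie in $M$. Moreover,
$\theta_1(y)=u_y$ for $y\in Y$.
\item For $1\le i\le3$, we have $\deg\theta_i\le p-i-1$ and
$\deg\varphi_i\le-p-i-1$.
\item Let $\tau\in M$ and $x=X-\tau$. There are constants
$\alpha=\alpha_\tau$ and $\beta$ such that
\[
 \theta_1=\frac\alpha x+\beta+O(x),\qquad
 \varphi_i=-\binom{2i}{i}\Bigl(\frac\alpha2\Bigr)^i x^{-2i-1}+O(x^{-2i})
 \quad(1\le i\le3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficients of $g$ and $1/g$ have powers of $f$ as denominators,
which proves the first claim. The series $\theta$ vanishes after the
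substitution $X=y+u_yZ$. The coefficient of $Z$ in this identity is
$F'(y)u_y+\theta_1(y)=0$.

(ii) The polynomial $\Phi P^2$ has total degree at most $2p$. Its homogeneous
part of degree $2p$ is the restriction of $\Phi Q_b^2/Z^2$ to $L_b$. By
Lemma~\ref{lem:envelope}, this is a multiple of
$\omega_b^2/Z^2$, and hence of $(X^p-XZ^{p-1})^2$. It contains no term in
$Z^i$ with $1\le i\le p-2$. Thus $\deg(\Theta_i/F^2)\le-i-1$ for $1\le i\le3$,
and \eqref{eq:binomial} gives both bounds.

(iii) We have $F=-x+x^p$. Hence $\theta_1=\Theta_1/(2F)$ has at most a simple
pole at $\tau$, and each $\Theta_j/F^2$ has at most a double pole. In the
expansion \eqref{eq:binomial} of $\varphi_i$, the only term that can have a
pole of order $2i+1$ is
\[
 \frac1F\binom{-1/2}{i}\Bigl(\frac{2\theta_1}{F}\Bigr)^i .
\]
Now use $2\theta_1/F=-2\alpha x^{-2}+O(x^{-1})$ and
$\binom{-1/2}{i}=(-\frac14)^i\binom{2i}{i}$.
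\end{proof}

\subsection{Differential Constraints}

Identity \eqref{eq:H} becomes a first-order differential equation for
$\theta$, which is linear when written in terms of $\varphi$.

\begin{proposition}\label{prop:pde}
We have
\begin{equation}\label{eq:pde}
 \theta+F\,\frac{\partial\theta}{\partial X}-Z\,\frac{\partial\theta}{\partial Z}
 \equiv Z\theta^2m \pmod{Z^{p-1}} .
\end{equation}
Consequently,
\begin{equation}\label{eq:phi-ode}
 m_{i-1}=(i+1)\varphi_i-F\varphi_i'\qquad(1\le i\le3).
\end{equation}
\end{proposition}

\begin{proof}
The form $G=\Phi Q^2$ has degree $2p+4$. Eliminating $\partial G/\partial W$
by Euler's identity and setting $W=1$, we obtain
\[
 \delta G=4G+F\,\frac{\partial G}{\partial X}+(Z^p-Z)\frac{\partial G}{\partial Z}.
\]
Since $G=Z^2\theta^2$, this gives
\[
 \delta G\equiv2Z^2\theta\Bigl(\theta+F\,\frac{\partial\theta}{\partial X}
 -Z\,\frac{\partial\theta}{\partial Z}\Bigr)\pmod{Z^{p+1}} .
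\]
By \eqref{eq:H}, also $\delta G=2Z^3P^3H=2Z^3\theta^3m$. This proves
\eqref{eq:pde}. Division by $\theta^2$ yields
\[
 \varphi-F\,\frac{\partial\varphi}{\partial X}+Z\,\frac{\partial\varphi}{\partial Z}
 \equiv Zm\pmod{Z^{p-1}},
\]
and \eqref{eq:phi-ode} follows because $p-1\ge4$.
\end{proof}

Identity \eqref{eq:first} below is the counterpart of the first-order
constraint in~\cite{Fang}. Identity \eqref{eq:second} is the second-order
constraint.

\begin{corollary}\label{cor:two}
Put $E=\theta_2/F$ and $N=(E'-m_1)/2$. All poles of $E$ and $N$ lie in $M$,
and
\begin{align}
 \theta_1'&=FR,\label{eq:first}\\
 \theta_1R+E&=FN.\label{eq:second}
\end{align}
Moreover, $\deg E\le-3$ and $\deg N\le-5$.
\end{corollary}

\begin{proof}
The coefficient of $Z$ in \eqref{eq:pde} is $F\theta_1'=F^2R$, which gives
\eqref{eq:first}. The coefficient of $Z^2$ is
$F\theta_2'-\theta_2=F^2m_1+2F\theta_1R$. Hence
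\[
 E=\theta_2'-Fm_1-2\theta_1R,
\]
so the poles of $E$ and $N$ lie in $M$ by Lemma~\ref{lem:basic}(i).
Substituting $\theta_2'=FE'-E$ gives \eqref{eq:second}. Finally,
Lemma~\ref{lem:basic}(ii) gives $\deg E\le-3$ and $\deg(\theta_1R)\le p-5$.
Thus $\deg N\le-5$ by \eqref{eq:second}.
\end{proof}

\section{Differential Rigidity of Large Arcs}\label{sec:rigidity}

In this section, we solve the constraints of Section~\ref{sec:transverse}
under the assumption
\begin{equation}\label{eq:range}
 p\ge11,\qquad 7t\le p+7 .
\end{equation}
The second inequality is equivalent to $|\A|>\frac67(p+1)$. We shall also use
the consequences
\begin{equation}\label{eq:range2}
 6t\le p+3,\qquad 3t<p .
\end{equation}
The first is clear for $t\le2$. For $t=3$ it holds because $p\ge17$, and for
$t\ge4$ it follows from $6t\le p+7-t$. The second follows from the first.

\subsection{The Arc Lies on a Rational Graph}

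\begin{lemma}\label{lem:wronskian}
Assume \eqref{eq:range}. Then $RN'-R'N=R^3$.
\end{lemma}

\begin{proof}
Put $\Omega=RN'-R'N-R^3$. All poles of $\Omega$ lie in $M$. We bound its
degree and the orders of these poles.

Differentiating \eqref{eq:second} and using \eqref{eq:first}, we obtain
\[
 FR^2+\theta_1R'+E'=FN'-N .
\]
Multiply this by $R$ and subtract $R'$ times \eqref{eq:second}. The terms in
$\theta_1$ cancel, leaving
\[
 F\Omega=RE'-R'E+RN .
\]
Both $R$ and $E$ have degree at most $-3$. The terms in $X^{-7}$ therefore
cancel in the expansion of $RE'-R'E$ at infinity, so this function has degree
at most $-8$. Also $\deg(RN)\le-8$. Hence
\begin{equation}\label{eq:omega-degree}
 \deg\Omega\le-p-8 .
\end{equation}

Now fix $\tau\in M$, and let $x,\alpha,\beta$ be as in
Lemma~\ref{lem:basic}(iii). We have $1/F=-x^{-1}(1+O(x^{p-1}))$ and
$\theta_1'=-\alpha x^{-2}+O(1)$. By \eqref{eq:first},
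\begin{equation}\label{eq:R-polar}
 R=\frac{\alpha}{x^3}+O(x^{-1}).
\end{equation}
Since $\Theta_2=\theta_1^2+2F^2E$ is a polynomial,
\[
 E=-\frac{\alpha^2}{2x^4}-\frac{\alpha\beta}{x^3}+O(x^{-2}),
 \qquad\text{while}\qquad
 \theta_1R=\frac{\alpha^2}{x^4}+\frac{\alpha\beta}{x^3}+O(x^{-2}).
\]
Thus \eqref{eq:second} gives
\begin{equation}\label{eq:N-polar}
 N=-\frac{\alpha^2}{2x^5}+O(x^{-3}).
\end{equation}
By \eqref{eq:R-polar} and \eqref{eq:N-polar},
\[
 \Omega=\Bigl(\frac52-\frac32-1\Bigr)\frac{\alpha^3}{x^9}+O(x^{-7})=O(x^{-7}).
\]
Therefore $f^7\Omega$ is a polynomial. By \eqref{eq:omega-degree}, its degree
is at most $7t-p-8<0$, so it is zero.
\end{proof}

\begin{proposition}\label{prop:graph}
Assume \eqref{eq:range}. There is a constant $c_0\in\F_p$ such that the
function
\[
 U=c_0+\sum_{\tau\in M}\frac{\alpha_\tau}{2(X-\tau)}
\]
satisfies
\[
 R=U''\ne0,\qquad \theta_1=U+FU',\qquad u_y=U(y)\quad(y\in Y).
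\]
\end{proposition}

\begin{proof}
We use the following observation twice. If a rational function has zero
derivative, at most simple poles, and degree less than $p$, then it has no
poles and is constant.

Suppose that $R=0$. By \eqref{eq:first} and Lemma~\ref{lem:basic}, the
observation applies to $\theta_1$. Then all $u_y$ are equal, so the lines
indexed by $Y$ pass through one point of $L_b$. This is impossible because
$|Y|\ge2$. Hence $R\ne0$.

Lemma~\ref{lem:wronskian} now says that $R=(N/R)'$. The derivative of a
rational function has no residues. Since $\deg R<0$, the expansion
\eqref{eq:R-polar} gives
\[
 R=\sum_{\tau\in M}\frac{\alpha_\tau}{(X-\tau)^3}=U_0'',
 \qquad\text{where}\qquad
 U_0=\sum_{\tau\in M}\frac{\alpha_\tau}{2(X-\tau)} .
\]
The function $\theta_1-U_0-FU_0'$ has derivative $FR-FU_0''=0$. It has at
most simple poles and degree at most $p-2$, so it is a constant $c_0$.
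Evaluating $\theta_1=U+FU'$ at $y\in Y$ gives $u_y=U(y)$.
\end{proof}

\subsection{The Third Transverse Coefficient}

We next show that $U$ determines $\varphi$ through order three. The formula
is the beginning of the Lagrange inversion series for the family of lines
$X=y+U(y)Z$, but we verify it directly.

\begin{lemma}\label{lem:lagrange}
Assume \eqref{eq:range}. For $1\le i\le3$,
\[
 \varphi_i=\frac{(-1)^i}{i!}\Bigl(\frac{U^i}{F}\Bigr)^{(i)},
 \qquad
 m_{i-1}=\frac{(-1)^{i+1}}{i!}\,(U^i)^{(i+1)} .
\]
\end{lemma}

\begin{proof}
Let $\widehat\varphi_i$ and $\widehat m_{i-1}$ denote the two right-hand
sides, and put $\D_i\psi=(i+1)\psi-F\psi'$. Since $F'=-1$, the Leibniz rule
gives $(F\psi)^{(i+1)}=-\D_i(\psi^{(i)})$. Taking $\psi=U^i/F$, we find
$\D_i\widehat\varphi_i=\widehat m_{i-1}$. Put
$r=\varphi_i-\widehat\varphi_i$. By \eqref{eq:phi-ode},
\begin{equation}\label{eq:r-ode}
 \D_ir=m_{i-1}-\widehat m_{i-1}.
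\end{equation}
It suffices to prove that $r=0$. All poles of $r$ lie in $\F_p=Y\cup M$.

Let $y\in Y$ and $x=X-y$. Expanding $1/\theta$ as a geometric series gives
\[
 \varphi_i=\frac{(-\theta_1)^i}{F^{i+1}}+O(x^{-i})
 =-\frac{u_y^i}{x^{i+1}}+O(x^{-i}).
\]
The polar part of $U^i/F$ at $y$ is $-u_y^i/x$, so the polar part of
$\widehat\varphi_i$ is $-u_y^i/x^{i+1}$. Hence $r=O(x^{-i})$. If $r$ had a
pole with leading term $\gamma x^{-j}$, where $1\le j\le i$, then $\D_ir$
would have leading term $(i+1-j)\gamma x^{-j}\ne0$. The right-hand side of
\eqref{eq:r-ode} is regular at $y$, so $r$ has no pole there.

Let $\tau\in M$ and $x=X-\tau$. Then
$U^i/F=-(\alpha_\tau/2)^ix^{-i-1}+O(x^{-i})$, and therefore
\[
 \widehat\varphi_i=-\binom{2i}{i}\Bigl(\frac{\alpha_\tau}2\Bigr)^ix^{-2i-1}
 +O(x^{-2i}).
\]
By Lemma~\ref{lem:basic}(iii), $r=O(x^{-2i})$. Thus $f^{2i}r$ is a polynomial.

Finally, $U^i/F$ is the sum of $c_0^i/F$ and a function of degree at most
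$-p-1$. Since $(1/F)'=1/F^2$, we get $\deg\widehat\varphi_i\le-p-i-1$. The
same bound holds for $\varphi_i$ by Lemma~\ref{lem:basic}(ii). Hence
\[
 \deg(f^{2i}r)\le i(2t-1)-p-1,
\]
which is negative for $i\le3$ by \eqref{eq:range2}.
\end{proof}

The series $m$ is built from the global form $H$. Restricting it to another
line of the arrangement gives a statement that no longer involves the adapted
coordinates.

\begin{proposition}\label{prop:osculation}
Assume \eqref{eq:range}, and let $a,c\in\A$ be distinct. There are a constant
$\kappa$ and a linear form $\lambda$ on $L_c$, nonzero at $L_a\cap L_c$, such
that $R_c-\kappa\lambda^{-3}$ vanishes to order at least three at
$L_a\cap L_c$.
\end{proposition}

\begin{proof}
Mark the point $a$, and choose $b\in\A\setminus\{a,c\}$. The line $L_c$ has
equation $X-yW-u_yZ=0$ for some $y\in Y$. Replacing $X$ by $X-u_yZ$, we may
assume that $u_y=0$. Then $Z$ is an affine coordinate on $L_c$ that vanishes
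at $L_a\cap L_c$.

The series $g(y,Z)$ is a square root of $\Phi(1,y,Z)$, which is a nonzero
constant multiple of $f_c^2$. Hence $g(y,Z)$ is a nonzero constant multiple
of $f_c$, and $m(y,Z)$ is a nonzero constant multiple of $R_c$.

Since $U(y)=0$, write $U=v_1x+v_2x^2+\cdots$ with $x=X-y$. Then
\[
 U^2=v_1^2x^2+2v_1v_2x^3+\cdots,\qquad
 U^3=v_1^3x^3+3v_1^2v_2x^4+\cdots .
\]
Lemma~\ref{lem:lagrange} gives
\[
 m_0(y)=2v_2,\qquad m_1(y)=-6v_1v_2,\qquad m_2(y)=12v_1^2v_2 .
\]
Therefore $m(y,Z)\equiv2v_2(1+v_1Z)^{-3}\pmod{Z^3}$, and we may take
$\lambda=W+v_1Z$.
\end{proof}

\section{Completion of the Proof}\label{sec:completion}

In this section, we show that $U$ has a single pole, and then prove the
results stated in the introduction.

\begin{proposition}\label{prop:conic}
If \eqref{eq:range} holds, then $\A$ is contained in a conic.
\end{proposition}

\begin{proof}
Fix adapted coordinates at a marked point $a$, and put
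\[
 J=3RR''-4R'^2 .
\]
The expression $3\psi\psi''-4\psi'^2$ vanishes identically for
$\psi=\kappa\lambda^{-3}$ whenever $\lambda$ has degree at most one. Its value
at a point depends only on the Taylor expansion of $\psi$ through order two.
Apply Proposition~\ref{prop:osculation} with the roles of the two points
exchanged, so that it describes $R_a$ at each point $L_a\cap L_c$. We obtain
\[
 J(y)=0\qquad(y\in Y).
\]

At $\tau\in M$, Proposition~\ref{prop:graph} gives
$R=\alpha_\tau x^{-3}+O(1)$, where $x=X-\tau$. Hence
\[
 J=(36-36)\,\alpha_\tau^2x^{-8}+O(x^{-5})=O(x^{-5}).
\]
Since $\deg J\le-8$, the function $f^5J$ is a polynomial of degree at most
$5t-8$. It has at least $p-t$ zeros, and $5t-8<p-t$ by \eqref{eq:range2}.
Thus $J=0$.

Suppose that $R$ has leading term $\gamma x^j$ at a finite point, or leading
term $\gamma X^j$ at infinity. The coefficient of the power $2j-2$ in $J$ is
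$-\gamma^2j(j+3)$. Therefore
\begin{equation}\label{eq:indicial}
 j(j+3)\equiv0\pmod p .
\end{equation}
A zero of $R=H(1,X,0)/f^3$ has multiplicity $j$ with $1\le j\le3t-3$. Since
$3t<p$, this contradicts \eqref{eq:indicial}. Hence $R$ has no zeros, and
\[
 R=\gamma\prod_{\tau\in M_0}(X-\tau)^{-3},\qquad
 M_0=\{\tau\in M:\alpha_\tau\ne0\}.
\]
Put $s=|M_0|$, so that $1\le s\le t<p$. At infinity, \eqref{eq:indicial} with
$j=-3s$ gives $9s(s-1)\equiv0\pmod p$. Thus $s=1$, and
\[
 U=c_0+\frac{c_1}{X-\tau},\qquad c_1\ne0 .
\]

Represent a point of $\A$ by the coefficients $(A_0,A_1,A_2)$ of its linear
form in $W,X,Z$. The points are $(0,0,1)$, $(1,0,0)$, and $(-y,1,-U(y))$ for
$y\in Y$. All of them lie on the nonsingular conic
\[
 (A_0+\tau A_1)(A_2+c_0A_1)=c_1A_1^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p\ge11$, the first assertion is Proposition~\ref{prop:conic}. For
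$p\in\{3,5\}$, the arc has $p+1$ points and is a conic by Segre's
theorem~\cite{SegreOvals}. For $p=7$, it has at least seven points, and it is
classical that $m'(2,7)=6$; see~\cite{HS}.

For the second assertion we use the known $12$-arc of $\PG(2,13)$; see, for
example,~\cite{BLplanar}. It consists of the affine points
\[
 (\pm3,\pm4),\qquad(\pm4,\pm3),\qquad(\pm1,\pm1),
\]
with all choices of signs. The first eight lie on the conic $x^2+y^2+1=0$, so
no three of them are collinear. The slopes of the lines from $(1,1)$ to the
other eleven points are
\[
 \infty,\ 0,\ 1,\ 3,\ 4,\ 5,\ 6,\ 8,\ 9,\ 10,\ 11,
\]
which are distinct. Sign changes preserve the set, so none of the points
$(\pm1,\pm1)$ is in a collinear triple. Hence the set is an arc. The only
conic through the first eight points misses $(1,1)$, and
$12=\frac67(13+1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mds}]
Duality preserves both MDS codes and generalized Reed--Solomon codes, so we
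may assume that $n-k>\frac67(p+1)-3$. The columns of a generator matrix form
an arc of $\PG(k-1,p)$, and $k\le p-1$ because
$n\ge k+2$~\cite[Section~5]{BLsurvey}. The projection from any $k-3$ of its
points is a planar arc of size $n-k+3$, which lies on a conic by
Theorem~\ref{thm:main}. This settles $k=3$.

For $k\ge4$, we use the projection theorem~\cite[Section~6]{BLsurvey}. It
states that, for $4\le k\le q-1$, an arc of $\PG(k-1,q)$ lies on a normal
rational curve if its projections from the $(k-3)$-subsets of one of its
$(k-2)$-subsets all lie on conics. Thus the columns lie on a normal rational
curve, which means that $C$ is a generalized Reed--Solomon code.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:near}]
For $p\ge37$, we have $p-4>\frac67(p+1)$, and Theorem~\ref{thm:main} applies.
For $p=19,23,29,31$, the known values of $m'(2,p)$ are $14,17,24,22$,
respectively~\cite{HS,Coolsaet}. Each is less than $p-4$.
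\end{proof}

\section{Concluding Remarks}

We have shown that arcs with more than $\frac67(p+1)$ points in a plane of
odd prime order lie on conics, and that no smaller constant works for all
primes. Together with the values $m'(2,7)=6$ and $m'(2,11)=10$ listed
in~\cite{HS}, the $12$-arc shows that the bound
$m'(2,p)\le\lfloor\frac67(p+1)\rfloor$ is attained for $p=7,11,13$. The proof
does not count points on the envelope and does not need its irreducible
components. It uses only the expansion of the envelope, through order three,
along the dual lines of the arc.

The asymptotic form of Problem~\ref{prob:segre} remains open. The constant
$7$ enters only through Lemma~\ref{lem:wronskian}, and the later steps need
only $6t\le p+3$. Identity \eqref{eq:pde} holds for every $t$ and contains
further constraints that we have not used. A better constant for large primes
would have to exploit them when the polynomial $f^7\Omega$, of degree at most
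$7t-p-8$, is nonzero.

Sections~\ref{sec:envelope} and~\ref{sec:transverse} and
Lemma~\ref{lem:wronskian} carry over to every field of characteristic at
least five, with $q$ in place of $p$. The primality of the order is used
afterwards, when a function with zero derivative is shown to be constant and
when \eqref{eq:indicial} is solved. Over extension fields these steps admit
additional solutions involving $p$th powers, as they must in view of the
complete arcs of size $q-\sqrt q+1$.

\end{document}
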